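\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{lmodern}

\title[The Hodge spectrum of projective varieties]{Eigenvalue bounds and Weyl's law for the Hodge Laplacian of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\newcommand{\Xs}{X_{\mathrm{sing}}}
\newcommand{\Xt}{\widetilde X}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
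\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that, on the regular part of a complex projective variety with arbitrary singularities, the Friedrichs extension of the Hodge Laplacian has discrete spectrum and obeys Weyl's law in every bidegree. If the variety has dimension $n$ and degree $D$, the number of eigenvalues up to $\lambda$ for the Fubini--Study metric is at most $CD(D+\lambda)^n$, where $C$ depends on $n$ alone. For smooth varieties we determine this number, up to dimensional constants, in terms of the polar degrees.
\end{abstract}

\maketitle

\section{Introduction}

In 1984, Cheng, Li and Yau \cite{CLY} showed that the heat kernel of a minimal submanifold of a space form can be bounded with no information on its second fundamental form. Algebraic varieties behave in a similar way. Gromov \cite{Gromov} estimated the number of small eigenvalues of an algebraic set by its degree. Following work of Nagase \cite{Nagase} and Pati \cite{Pati} in dimensions two and three, Li and Tian \cite{LiTian} compared the heat kernel of any projective variety with that of a projective space. In particular, on a variety of dimension $n$ and degree $D$, singular or not, the Laplacian on functions has at most $C(n)D(1+\lambda)^n$ eigenvalues up to $\lambda$.

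Differential forms are harder to treat. The Weitzenb\"ock formula now contains a curvature term, which is not controlled by the degree and is in general unbounded near the singular set. Even the discreteness of the spectrum becomes a problem. Using estimates of Pardon and Stern \cite{PS2}, Grieser and Lesch \cite{GL} gave the following partial answer.

\begin{theorem}[Grieser--Lesch]
Let $X$ be a complex projective variety of dimension $n$ with isolated singularities. The Friedrichs extension of the Hodge Laplacian on $k$-forms on the regular part of $X$ has discrete spectrum for $k\ne n-1,n,n+1$.
\end{theorem}

The case of curves is well understood by the work of Br\"uning and Lesch \cite{BL}. For arbitrary singularities, Bei \cite{Bei} proved discreteness and an eigenvalue growth estimate in the bidegrees $(n,q)$, and he obtained further results for surfaces and for isolated singularities. Among the open problems recalled in the introduction of \cite{Bei} are the behavior of the heat operator on forms and the existence of self-adjoint extensions of $d+d^*$ and $\db+\db^*$ with discrete spectrum.

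The purpose of this paper is to solve the discreteness problem in all degrees and for all singularities, with sharp quantitative bounds. By a \emph{variety} we mean a reduced closed algebraic subset $X\subset\PP^N$ of pure dimension $n\ge1$. Unless we say otherwise, its regular part $\Xr$ carries the Fubini--Study form $i\p\db\log|z|^2$. We denote by $\Delta$ the Friedrichs extension of $dd^*+d^*d$, initially defined on smooth forms with compact support in $\Xr$. Let $\cN^{p,q}_X(\lambda)$ be the rank of its spectral projection onto $[0,\lambda]$ in bidegree $(p,q)$, and let $\cN_X=\sum_{p,q}\cN_X^{p,q}$.

\begin{theorem}\label{thm.bound}
There is a constant $C$, depending only on $n$, such that every variety $X\subset\PP^N$ of dimension $n$ and degree $D$ satisfies
$$
\cN_X(\lambda)\le C\,D\,(D+\lambda)^n\qquad\text{for all }\lambda\ge0.
$$
In particular, $\Delta$ has discrete spectrum in every degree.
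\end{theorem}

The term $D^{n+1}$, which is absent for functions, cannot be removed: it is the order of the middle Betti number of a smooth hypersurface of large degree. The term $D\lambda^n$ is optimal too, by the next result.

\begin{theorem}\label{thm.weyl}
Let $X\subset\PP^N$ be a variety of dimension $n$, endowed with the restriction of any K\"ahler metric of $\PP^N$. For all $0\le p,q\le n$,
$$
\lim_{\lambda\to\infty}\frac{\cN^{p,q}_X(\lambda)}{\lambda^n}=\binom np\binom nq\frac{\Vol(\Xr)}{(4\pi)^n\,n!}.
$$
\end{theorem}

\begin{corollary}\label{cor.heat}
Let $X$ be as in Theorem \ref{thm.weyl}.
\begin{enumerate}
\item The heat operator $e^{-\tau\Delta}$ is of trace class for all $\tau>0$. Its trace in bidegree $(p,q)$ is asymptotic to $\binom np\binom nq(4\pi\tau)^{-n}\Vol(\Xr)$ as $\tau\to0$. For the Fubini--Study metric, $\Tr e^{-\tau\Delta}\le C(n)D(D+1/\tau)^n$.
\item The operator $d+d^*$, and the operator $\db+\db^*$ on forms of type $(p,\bullet)$ for each $p$, have self-adjoint extensions with discrete spectrum.
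\end{enumerate}
\end{corollary}

As far as we know, Theorem \ref{thm.bound} is new even for smooth varieties. In that case we can say more. Let $J$ be the bundle of $1$-jets of $\cO_X(1)$ and let $H$ be the hyperplane class. The \emph{polar degrees} of $X$ are the numbers $\mu_j=\int_Xc_j(J)H^{n-j}$, $0\le j\le n$. They are nonnegative because $J$ is globally generated. One has $\mu_0=D$, and $\mu_j=D(D-1)^j$ for a hypersurface.

\begin{theorem}\label{thm.smooth}
There is a constant $C$, depending only on $n$, such that every smooth variety $X\subset\PP^N$ of dimension $n$ satisfies
$$
\frac1C\sum_{j=0}^n\mu_j\lambda^{n-j}\le\cN_X(\lambda)\le C\sum_{j=0}^n\mu_j\lambda^{n-j}\qquad\text{for all }\lambda\ge C.
$$
\end{theorem}

One of our estimates resembles an idea of Cavalcante, Mendes and Vit\'orio \cite{CMV}. For free boundary submanifolds of the ball, they combined Bochner's method with a Hardy type inequality that comes from the position vector of the ambient space \cite{BMV}, and so obtained vanishing theorems with purely dimensional constants. On a complex submanifold two similar ingredients merge into one inequality, Lemma \ref{lem.hardy}, in which the second fundamental form does not appear. Applied to the ambient potential $\log|z|^2$, it gives a spectral gap of order $m$ for $\cO(-m)$-valued forms of degree less than $n$. The main new step, Proposition \ref{prop.count}, turns this vanishing theorem into a count of the eigenvalues of ordinary forms up to $\lambda\approx m$. It uses a Koszul complex, a Hilbert--Schmidt estimate that does not see the codimension, and an induction on the holomorphic degree.

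Several tools are borrowed. Lemma \ref{lem.hardy} is a form of the estimates of Nakano and of Donnelly and Fefferman \cite{DF}. Its use with complete metrics approximating an incomplete one follows Ohsawa \cite{Ohsawa} and Pardon and Stern \cite{PS1}. Koszul complexes were combined with $L^2$ estimates by H\"ormander \cite{Hormander}, and the algebra in Claim \ref{claim.koszul} is that of the homological perturbation lemma. Claim \ref{claim.twist}, which also yields the lower bound in Theorem \ref{thm.smooth}, is a variant of the argument of Vafa and Witten \cite{VW}.

On singular varieties our theorems concern the Friedrichs extension only, and the extensions in Corollary \ref{cor.heat}(2) come from an abstract construction. We also do not know the answers to the following.

\medskip
\noindent{\bf Open questions:} {\it If only $k$-forms are counted, with $k<n$, can the sums in Theorem \ref{thm.smooth} be stopped at $j=k$? How large is the remainder in Theorem \ref{thm.weyl}?}

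\section{Preliminaries}

The letters $C$ and $c$ denote positive constants that depend only on $n$ and may change from line to line. A \emph{test form} is a smooth form with compact support. We write $b(U)$ for the sum of the Betti numbers of a space $U$ and $e(U)$ for its Euler characteristic. For the standard facts on K\"ahler manifolds used below, see \cite[Chapters VI--VIII]{Demailly}.

Let $(Y,\omega)$ be a K\"ahler manifold of dimension $n$ and let $F$ be a Hermitian holomorphic line bundle on $Y$. A metric given locally by $e^{-\varphi}$ has curvature form $i\p\db\varphi$. For an $F$-valued form $u$ we set
$$
Q(u)=\|\db u\|^2+\|\db^*u\|^2,\qquad\Box=\db\db^*+\db^*\db .
$$
If $Y$ is complete, then $\Box$ is essentially self-adjoint. Its form domain consists of all $u$ with $u,\db u,\db^*u\in L^2$, and test forms are dense in this domain. Moreover, $\db$ and $\db^*$ commute with the spectral projections of $\Box$. On scalar forms, $2\Box$ is the Hodge Laplacian.

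\begin{lemma}[Bochner--Hardy inequality]\label{lem.hardy}
Let $h'$ be a metric on $F$ with curvature $-m\omega$, where $m>0$, and let $f$ be a smooth real function. With respect to the metric $h'e^{2f}$, every $F$-valued test form $u$ of degree $k<n$ satisfies
$$
\sqrt{m(n-k)}\,\|u\|\le Q(u)^{1/2}+\big\||\db f|\,u\big\|.
$$
\end{lemma}

\begin{proof}
For the metric $h'$, the curvature term of the Bochner--Kodaira--Nakano formula equals $m(n-k)$ in degree $k$. Hence $Q(v)\ge m(n-k)\|v\|^2$ for this metric. The map $u\mapsto v=e^fu$ is an isometry from $h'e^{2f}$ to $h'$. Under it, the operators $\db$ and $\db^*$ acting on $v$ become $\db+\db f\wedge{}$ and $\db^*+(\db f\wedge{})^*$ acting on $u$. The lemma follows from the triangle inequality and the identity $|\db f\wedge u|^2+|(\db f\wedge{})^*u|^2=|\db f|^2|u|^2$.
\end{proof}

To see the relation with \cite{CMV}, let $Y\subset\C^N$, $\omega=i\p\db|z|^2$, $h'=e^{m|z|^2}$ and $f=-m|z|^2/2$. Optimizing in $m$ gives $(n-k)\|u\|^2\le2\,Q(u)^{1/2}\||z|u\|$. Thus $\|u\|^2\le\big(\frac2{n-k}\big)^2Q(u)$ for test forms in the unit ball, which is the analogue for forms of the Hardy type inequality used there.

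Next, let $\Xt$ be a smooth projective variety of dimension $n$, let $E=\sum E_i$ be a divisor with simple normal crossings, and put $U=\Xt\setminus E$. Choose sections $\zeta_i$ defining $E_i$ and smooth metrics on $\cO(E_i)$ with $t_i=-\log|\zeta_i|^2\ge1$. A K\"ahler metric on $U$ is of \emph{Poincar\'e type} if, in small coordinate polydiscs where $E=\{z_1\cdots z_l=0\}$, it is quasi-isometric to
\begin{equation}\label{eq.model}
\sum_{j\le l}\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2\ell_j^2}+\sum_{j>l}i\,dz_j\wedge d\bar z_j,\qquad\ell_j=-\log|z_j|^2 .
\end{equation}
The following lemma is of a well-known kind (see \cite{Zucker} and \cite{HLWY}). We include the short proof.

\begin{lemma}[$L^2$ Dolbeault lemma]\label{lem.dolbeault}
Let $F$ be a line bundle on $\Xt$ with a smooth metric $h_F$, and let $0<\tau_i<1$. For a metric of Poincar\'e type on $U$ and the metric $h_F\prod_ie^{-\tau_it_i}t_i^3$ on $F$, the $L^2$ cohomology of $\db$ in bidegree $(p,q)$ is isomorphic to $H^q(\Xt,\Omega^p(\log E)\otimes F)$.
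\end{lemma}

\begin{proof}
Consider the sheaves on $\Xt$ of forms $u$ such that $u$ and $\db u$ are locally square integrable up to $E$. They are fine, since smooth functions on $\Xt$ have bounded differential. It suffices to show that they resolve $\Omega^p(\log E)\otimes F$.

On a small polydisc we may use the metric \eqref{eq.model} and the weight $e^{-|z|^2}\prod_{j\le l}|z_j|^{2\tau_j}\ell_j^3$. Regard $(p,q)$-forms as $(n,q)$-forms with values in $\Omega^p\otimes(\Omega^n)^{-1}$. The coframe $dz_1/z_1,\dots,dz_l/z_l,dz_{l+1},\dots,dz_n$ splits this bundle orthogonally into holomorphic line bundles. Including the weight, their metrics are $e^{-|z|^2}\prod|z_j|^{2\tau_j}\ell_j^{k_j}$ with $k_j\in\{1,3\}$, and their curvature is at least \eqref{eq.model}. The complement of $E$ in the polydisc is Stein, so H\"ormander's theorem \cite[VIII.6]{Demailly} gives exactness for $q\ge1$. Finally, Laurent expansion and $0<\tau_j<1$ show that a holomorphic $p$-form is locally square integrable exactly when its coefficients in the above coframe extend holomorphically across $E$.
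\end{proof}

Now let $L$ be a line bundle on $\Xt$, fix a base point free linear system of sections of $L^m$, and let $X_i$ be the intersection of $i$ general members, so that $\Xt=X_0\supset X_1\supset\dots\supset X_n$. Each $X_i$ is smooth and transverse to the strata of $E$. Put $U_i=X_i\setminus E$. Here we allow $E=\emptyset$.

\begin{lemma}\label{lem.betti}
We have $\sum_{p,q}\dim H^q(\Xt,\Omega^p(\log E)\otimes L^{-m})\le2\sum_{i=0}^nb(U_i)$.
\end{lemma}

\begin{proof}
Write $\Omega_i^p=\Omega^p_{X_i}(\log E\cap X_i)$. There are exact sequences
\begin{equation}\label{eq.sequences}
\begin{gathered}
0\to\Omega_i^p\otimes L^{-m}\to\Omega_i^p\to\Omega_i^p|_{X_{i+1}}\to0,\\
0\to\Omega_{i+1}^{p-1}\otimes L^{-m}\to\Omega_i^p|_{X_{i+1}}\to\Omega^p_{i+1}\to0 .
\end{gathered}
\end{equation}
By Deligne's theorem \cite{Deligne}, $\sum_{p,q}\dim H^q(\Omega_i^p)=b(U_i)$. Hence the numbers $h_i=\sum_{p,q}\dim H^q(\Omega_i^p\otimes L^{-m})$ satisfy $h_i\le b(U_i)+b(U_{i+1})+h_{i+1}$ for $i<n$, and $h_n=b(U_n)$.
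\end{proof}

We shall estimate these Betti numbers with the two results below. For the first, see \cite[Part II, \S1.2]{GM}. For the second, see \cite{AS} and \cite{Katz}.

\begin{lemma}[Lefschetz theorem]\label{lem.lefschetz}
Let $V$ be a smooth locally closed subvariety of a projective space, of pure dimension $k$, and let $V'$ be its intersection with a general hypersurface of a given degree. Then $b_j(V)\le b_j(V')$ for $j<k$.
\end{lemma}

\begin{lemma}[Adolphson--Sperber]\label{lem.as}
If $V\subset\C^M$ is the zero set of $r$ polynomials of degree at most $\ell$, where $\ell\ge1$, then $|e(V)|\le C(M,r)\,\ell^M$.
\end{lemma}

\section{From vanishing to counting}

In this section $(Y,\omega)$ is a complete K\"ahler manifold of dimension $n$, possibly compact, and $L$ is a Hermitian holomorphic line bundle on $Y$. For an integer $m\ge0$, let $N_{p,q}(m;\lambda)\in[0,\infty]$ be the rank of the spectral projection of $\Box$ onto $[0,\lambda]$, on $(p,q)$-forms with values in $L^{-m}$. Put $N_p=\sum_qN_{p,q}$. Given a number $B$, consider the following conditions on an integer $m\ge1$.
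\begin{itemize}
\item[(a)] There are finitely many holomorphic sections $s_a$ of $L^m$ such that, at every point, $|s|^2=\sum_a|s_a|^2$ lies in $[\frac14,4]$ and $|\nabla s|^2=\sum_a|\nabla s_a|^2\le4nm$. Here $\nabla$ is the Chern connection.
\item[(b)] $Q(u)\ge\frac m4\|u\|^2$ for all $L^{-m}$-valued test forms of degree less than $n$.
\item[(c)] $N_{p,n-p}(m;0)\le B$ for all $p$.
\end{itemize}

\begin{proposition}\label{prop.count}
There is $R=R(n)$ with the following property. If $\lambda\ge1$ and {\rm(a)}, {\rm(b)}, {\rm(c)} hold for all integers $m\in[\lambda,R\lambda]$, then $\sum_pN_p(0;\lambda)\le CB$.
\end{proposition}

We first compare the twisted and the untwisted spectra in both directions. It is essential that no constant depends on the number of sections in (a).

\begin{claim}\label{claim.twist}
If {\rm(a)} holds for $m$, then $N_{p,q}(m;m)\le32\,N_{p,q}(0;64(n+1)m)$.
\end{claim}

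\begin{proof}
Let $u$ be a unit vector in the spectral subspace on the left. The $s_au$ are scalar forms with $\db(s_au)=s_a\db u$ and $|\db^*(s_au)-s_a\db^*u|\le|\nabla s_a||u|$. Therefore
$$
\sum_a\|s_au\|^2\ge\frac14,\qquad\sum_aQ(s_au)\le8Q(u)+8nm\le8(n+1)m .
$$
If $\Pi$ is the spectral projection on the right, it follows that $\sum_a\|(1-\Pi)s_au\|^2\le\frac18$, and so $\sum_a\|\Pi s_au\|^2\ge\frac18$. Let $u_1,\dots,u_k$ be orthonormal vectors of this kind, and let $(v_j)$ be an orthonormal basis of the range of $\Pi$. Denote by $s_a^*$ the section of $L^{-m}$ metrically dual to $s_a$. By Bessel's inequality,
$$
\frac k8\le\sum_{a,j}\sum_i|(u_i,s_a^*v_j)|^2\le\sum_{a,j}\|s_a^*v_j\|^2\le4\operatorname{rank}\Pi .\qedhere
$$
\end{proof}

\begin{claim}\label{claim.koszul}
If {\rm(a)} holds for $m$, then $N_p(0;cm)\le C\sum_{j=1}^{n+1}N_p(jm;m/8)$.
\end{claim}

\begin{proof}
We may assume that the sum on the right, which we call $\Sigma$, is finite. Let $V$ be a Hermitian vector space with an orthonormal basis $(e_a)$ indexed like the sections. For $0\le j\le n+1$, let $\cK_j$ be the Hilbert space of $L^2$ forms of type $(p,\bullet)$ with values in $\Lambda^jV\otimes L^{-jm}$. Let $\pi_0$ be the projection of $\bigoplus_j\cK_j$ onto the space $\cK_0$ of scalar forms. We treat the $e_a$ as odd variables that anticommute with $1$-forms, so that $\db(e_I\wedge w)=(-1)^{|I|}e_I\wedge\db w$. With $\iota_a$ the contraction dual to $e_a$, put
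$$
\kappa=\sqrt m\sum_as_a\iota_a,\qquad\fd=\db+\kappa .
$$
The operator $\kappa$ is an odd derivation that maps $\cK_j$ to $\cK_{j-1}$ and has norm at most $2\sqrt m$. It preserves the domain of $\db$, and $\kappa^2=\kappa\db+\db\kappa=0$.

\smallskip
\emph{Step 1: a pointwise homotopy.} Define
$$
\sigma=\frac1{\sqrt m\,|s|^2}\sum_as_a^*e_a,\qquad\gamma=\sum_{j=0}^n(-1)^j\sigma\wedge(\db\sigma)^j .
$$
Then $\kappa\sigma=1$, so $\fd\sigma=1+\db\sigma$ and $\fd(\db\sigma)=0$. As $(\db\sigma)^{n+1}=0$, we get $\fd\gamma=1$. By (a), $|\sigma|\le2/\sqrt m$ and $|\db\sigma|\le2|\nabla s|/(\sqrt m|s|^2)\le C$. At each point, $\db\sigma$ is a sum of $n$ products of a unit $(0,1)$-covector with a vector of $V\otimes L^{-m}$ of length at most $C$. Thus exterior multiplication by $\gamma$, which we denote by the same letter, has norm at most $C/\sqrt m$, whatever the dimension of $V$. Since $\db\gamma=1-\kappa\gamma$ is bounded, every $u\in\cK_0$ in the domain of $\db$ has $\gamma u$ in the domain of $\db$, and
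\begin{equation}\label{eq.homotopy1}
u=\fd(\gamma u)+\gamma\,\db u .
\end{equation}

\emph{Step 2: a spectral homotopy.} For $j\ge1$, let $P_j$ be the spectral projection onto $[0,m/8]$ on $L^{-jm}$-valued forms of type $(p,\bullet)$, and let $G_j=\db^*\Box^{-1}(1-P_j)$. Then $\|G_j\|^2\le8/m$. Define operators on $\cK_j$ by
$$
P(e_I\wedge w)=e_I\wedge P_jw,\qquad G(e_I\wedge w)=(-1)^je_I\wedge G_jw,
$$
and put $P=1$, $G=0$ on $\cK_0$. They preserve the domain of $\db$, on which $\db G+G\db=1-P$. Consequently
$$
\fd(1+\kappa G)-(1+\kappa G)\db=\kappa-\kappa(\db G+G\db)=\kappa P .
$$
The operator $\kappa G$ lowers $j$ and has norm at most $C$. So $S=(1+\kappa G)^{-1}=\sum_{i=0}^{n+1}(-\kappa G)^i$ has norm at most $C$, preserves the domain of $\db$, and is the identity on $\cK_0$. The last identity becomes $S\fd=\db S+S\kappa PS$. Applying $\pi_0S$ to \eqref{eq.homotopy1}, we obtain
\begin{equation}\label{eq.homotopy2}
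u=\db Ku+K\db u+Tu,\qquad K=\pi_0S\gamma,\quad T=(\pi_0S\kappa P)(S\gamma),
\end{equation}
where $\|K\|\le\|S\gamma\|\le C/\sqrt m$.

\smallskip
\emph{Step 3: the Hilbert--Schmidt norm of $T$.} The operator $\pi_0S\kappa P$ vanishes on $\cK_0$ and equals $(-\kappa G)^{j-1}\kappa P$ on $\cK_j$ for $j\ge1$. If $w$ is a unit vector in the range of $P_j$ and $|I|=j$, it sends $e_I\wedge w$ to
$$
m^{j/2}\sum\pm\,s_{a_1}G_1s_{a_2}G_2\cdots G_{j-1}s_{a_j}w,
$$
where the sum runs over the $j!$ orderings $(a_1,\dots,a_j)$ of $I$. We use the inequality $\sum_a\|s_av\|^2\le4\|v\|^2$ for the indices $a_1,\dots,a_j$ in turn, and find
\begin{align*}
\sum_{|I|=j}\|\pi_0S\kappa P(e_I\wedge w)\|^2&\le j!\,m^j\sum_{a_1,\dots,a_j}\|s_{a_1}G_1\cdots G_{j-1}s_{a_j}w\|^2\\
&\le j!\,m^j4^j(8/m)^{j-1}\le Cm .
\end{align*}
Summing over orthonormal bases of the ranges of the $P_j$ gives $\|\pi_0S\kappa P\|^2_{HS}\le Cm\Sigma$. Hence $\|T\|_{HS}^2\le C\Sigma$.

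Finally, let $u\in\cK_0$ be a unit vector with $Q(u)\le cm$. Pairing \eqref{eq.homotopy2} with $u$ yields
$$
1\le\|K\|\big(\|\db^*u\|+\|\db u\|\big)+\|Tu\|\le C\sqrt c+\|Tu\| .
$$
For small $c=c(n)$ we get $\|Tu\|\ge\frac12$. Therefore $N_p(0;cm)\le4\|T\|_{HS}^2\le C\Sigma$.
\end{proof}

\begin{claim}\label{claim.descent}
If {\rm(a)}, {\rm(b)}, {\rm(c)} hold for $m$, then
$$
N_p(m;m/8)\le B+64\sum_{p'<p}N_{p'}(0;64(n+1)m).
$$
\end{claim}

\begin{proof}
By (b), $N_{p,q}(m;m/8)=0$ for $p+q<n$. In particular, $\db^*$ vanishes on the spectral subspace of $(0,m/8]$ in bidegree $(p,n-p)$. So $\db$ maps this subspace injectively into the corresponding one in bidegree $(p,n-p+1)$. By (c) and Claim \ref{claim.twist},
$$
N_p(m;m/8)\le B+2\sum_{q>n-p}N_{p,q}(m;m/8)\le B+64\sum_{q>n-p}N_{p,q}(0;64(n+1)m).
$$
On scalar forms the Hodge star commutes with $\Box$ and takes bidegree $(p,q)$ to $(n-q,n-p)$. In the last sum we have $n-q<p$, and the claim follows.
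\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.count}]
Let $\nu\ge1$ and $m=\lceil\nu/c\rceil$, where $c\le1$ is the constant of Claim \ref{claim.koszul}. Apply that claim for $m$, and then Claim \ref{claim.descent} for $m,2m,\dots,(n+1)m$. This gives $C_1=C_1(n)\ge1$ such that
$$
N_p(0;\nu)\le C_1\Big(B+\sum_{p'<p}N_{p'}(0;C_1\nu)\Big)
$$
whenever (a), (b), (c) hold for all integers in $[\nu,C_1\nu]$. For $p=0$ the sum is empty. By induction on $p$, we have $N_p(0;\nu)\le CB$ whenever the conditions hold in $[\nu,C_1^{p+1}\nu]$. We take $R=C_1^{n+1}$.
\end{proof}

\section{Proof of Theorem \ref{thm.bound}}

Since $\cN_X$ is nondecreasing, it is enough to consider $\lambda\ge1$. We prove a slightly more general statement, which will be needed for Weyl's law.

\begin{proposition}\label{prop.general}
Let $h$ be a smooth metric on $L=\cO_{\PP^N}(1)$ whose curvature $\omega$ is a K\"ahler form. There is $\lambda_0=\lambda_0(h)\ge1$ such that every variety $X\subset\PP^N$ of dimension $n$ and degree $D$, endowed with $\omega$, satisfies $\cN_X(\lambda)\le CD(D+\lambda)^n$ for $\lambda\ge\lambda_0$. The constant $C$ depends only on $n$. For the Fubini--Study metric one can take $\lambda_0=1$.
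\end{proposition}

We shall apply Proposition \ref{prop.count} to complete metrics on a Zariski open subset of $X$. We may assume $N>n$: if $X=\PP^N$, the map $g$ below is replaced by a linear inclusion. A general linear projection $g:X\to\PP^{n+1}$ is finite and birational onto a reduced hypersurface $\{\Phi=0\}$ of degree $D$. In general coordinates, the polynomial $\Psi=z_0\,\p\Phi/\p z_{n+1}$ vanishes identically on no component of this hypersurface. The set $\{\Phi=0,\ \Psi\ne0\}$ is smooth and affine. In particular it is normal, so its preimage $U\subset X$ is isomorphic to it. Thus $U$ is a dense Zariski open subset of $\Xr$.

By Hironaka's theorem there is a resolution $\Xt\to X$, obtained by blowing up centers over $X\setminus U$, such that $E=\Xt\setminus U=\sum E_i$ has simple normal crossings. We keep the notation $L$, $h$, $\omega$ for the pullbacks to $\Xt$. There are positive integers $A$ and $a_i$ such that $L^A\otimes\cO(-\sum a_iE_i)$ is ample. Indeed, the blow-ups provide such a bundle with $a_i\ge0$, and we can add the divisor of $\Psi$, which is a section of $L^D$ vanishing exactly on $E$.

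Choose metrics on the bundles $\cO(E_i)$, with curvatures $\theta_i$, such that $A\omega-\sum a_i\theta_i$ is a K\"ahler form on $\Xt$. With $t_i=-\log|\zeta_i|^2$ as before, set $t=\sum(a_it_i+\log t_i)$. After scaling the metrics so that all $t_i$ are large, we have $t\ge1$, and
$$
\omega_P=A\omega-i\p\db t=A\omega-\sum_j\Big(a_j+\frac1{t_j}\Big)\theta_j+\sum_j\frac{i\p t_j\wedge\db t_j}{t_j^2}
$$
is a K\"ahler metric of Poincar\'e type on $U$. The form $\p\log t$ is bounded with respect to $\omega_P$. For $0<\eps\le\frac1{4A}$ and $0\le\delta\le\eps$, define
\begin{align*}
\omega_{\eps,\delta}&=\omega-i\p\db(\eps\log t+\delta t)\\
&=\Big(1-\frac{A\eps}t-A\delta\Big)\omega+\Big(\frac\eps t+\delta\Big)\omega_P+\eps\,\frac{i\p t\wedge\db t}{t^2}.
\end{align*}
From the second line we read off that
\begin{equation}\label{eq.metrics}
\omega_{\eps,\delta}\ge\frac\omega2,\qquad|\db\log t|^2_{\omega_{\eps,\delta}}\le\frac1\eps,\qquad\frac12\,\omega_{\eps,0}\le\omega_{\eps,\delta}\le\Big(1+\frac{\delta t}\eps\Big)\omega_{\eps,0}.
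\end{equation}
As $\log t$ is proper on $U$, all these K\"ahler metrics are complete. For $\delta>0$ they are of Poincar\'e type. We now check (a), (b), (c) for the manifold $(U,\omega_{\eps,0})$ and the bundle $(L,h)$.

\begin{claim}\label{claim.a}
There is $\lambda_0(h)\ge1$, equal to $1$ for the Fubini--Study metric, such that {\rm(a)} holds for all $m\ge\lambda_0$.
\end{claim}

\begin{proof}
For the Fubini--Study metric, take the components of $z^{\otimes m}$, for which $|s|=1$. In general, take an $L^2$-orthonormal basis of $H^0(\PP^N,L^m)$, multiplied by a suitable constant. By the expansion of the Bergman kernel \cite{Zelditch}, $|s|^2\to1$ in $C^2(\PP^N)$ as $m\to\infty$. In both cases, for $m\ge\lambda_0$, the nonnegative $(1,1)$-form $\sum_ai\nabla s_a\wedge\overline{\nabla s_a}$, where $h^m$ is used to pair the values, equals
$$
m|s|^2\omega+i\p\db|s|^2\le2m\omega .
$$
Restrict this to $U$, use $\omega\le2\omega_{\eps,0}$, and take the trace.
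\end{proof}

For fixed $m$ and $\eps$, let $\|\cdot\|_\delta$ and $Q_\delta$ refer to the metric $\omega_{\eps,\delta}$ on $U$ and the metric $h^{-m}e^{-m\delta t}$ on $L^{-m}$.

\begin{claim}\label{claim.b}
If $m\eps\le1$ and $0\le\delta\le\eps$, then $Q_\delta(u)\ge\frac m4\|u\|_\delta^2$ for all $L^{-m}$-valued test forms of degree less than $n$. In particular, {\rm(b)} holds.
\end{claim}

\begin{proof}
The metric $h'=h^{-m}e^{-m\delta t}t^{-m\eps}$ has curvature $-m\omega_{\eps,\delta}$. Apply Lemma \ref{lem.hardy} with $f=\frac{m\eps}2\log t$. By \eqref{eq.metrics}, $|\db f|\le m\sqrt\eps/2\le\sqrt m/2$, so the last term in the lemma is absorbed by its left side.
\end{proof}

\begin{claim}\label{claim.c}
If $m\eps\le1$, then $N_{p,n-p}(m;0)\le\dim H^{n-p}(\Xt,\Omega^p(\log E)\otimes L^{-m})$.
\end{claim}

\begin{proof}
Suppose not. Then there is a finite-dimensional space $W$ of $L^2$ harmonic $(p,n-p)$-forms whose dimension exceeds the right side. By \eqref{eq.metrics}, every $\alpha\in W$ satisfies
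\begin{equation}\label{eq.uniform}
\|\alpha\|_\delta^2\le M\|\alpha\|^2_0,\qquad M=2^n\sup_{x\ge0}\,(1+x/\eps)^ne^{-mx},
\end{equation}
and $M$ does not depend on $\delta$.

Let $\delta>0$ be so small that $\tau_i=m\delta a_i/2<1$ for all $i$, and let $\|\cdot\|_*$ be the norm of Lemma \ref{lem.dolbeault} for these exponents. Up to constants depending on $\delta$, it dominates $\|\cdot\|_\delta$ and is dominated by $\|\cdot\|_{\delta/4}$. So the elements of $W$ have classes in the cohomology group of that lemma, and the class of some $\alpha_\delta\in W$ with $\|\alpha_\delta\|_0=1$ vanishes. If $p=n$, this is already a contradiction. Otherwise $\alpha_\delta=\db\beta_\delta$ with $\|\beta_\delta\|_\delta<\infty$.

Choose $\beta_\delta$ of least norm $\|\cdot\|_\delta$. Then $\db^*\beta_\delta=0$. By completeness Claim \ref{claim.b} applies to $\beta_\delta$, and with \eqref{eq.uniform} it gives $\|\beta_\delta\|^2_\delta\le4M/m$. Along a sequence $\delta\to0$, the forms $\alpha_\delta$ converge to a unit vector $\alpha\in W$, and the forms $\beta_\delta$ converge weakly on compact subsets of $U$ to a form $\beta$. The metrics converge locally uniformly, so $\|\beta\|_0^2\le4M/m$ and $\db\beta=\alpha$. Since $\alpha$ is harmonic and $\omega_{\eps,0}$ is complete, $\|\alpha\|_0^2=(\beta,\db^*\alpha)_0=0$, a contradiction.
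\end{proof}

\begin{claim}\label{claim.degree}
For all $m\ge1$ and all $p,q$,
$$
\dim H^q(\Xt,\Omega^p(\log E)\otimes L^{-m})\le CD(D+m)^n.
$$
\end{claim}

\begin{proof}
We use Lemma \ref{lem.betti} with the hypersurfaces of degree $m$ in $\PP^{n+1}$. Each $U_i$ is smooth and affine of dimension $n-i$, so it has no cohomology above degree $n-i$. Lemma \ref{lem.lefschetz} then gives $b(U_i)\le|e(U_i)|+2b(U_{i+1})$ for $i<n$, while $b(U_n)=e(U_n)$. It remains to bound the Euler characteristics.

In the chart $z_0\ne0$, the set $U_i$ is the difference of two nested closed subsets of $\C^{n+1}$, each defined by at most $n+2$ equations of degree at most $\max\{D,m\}$. The Euler characteristic of complex varieties is additive, so Lemma \ref{lem.as} shows that $|e(U_i)|\le CD^{n+1}$ for $m=D,2D,\dots,(n+1)D$. On the other hand, the logarithmic Gauss--Bonnet formula and adjunction give, with $H=c_1(L)$,
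\begin{equation}\label{eq.euler}
e(U_i)=\int_{\Xt}c\big(T_{\Xt}(-\log E)\big)\Big(\frac{mH}{1+mH}\Big)^i .
\end{equation}
This is a polynomial in $m$ of degree at most $n$. Lagrange interpolation at the $n+1$ points above yields $|e(U_i)|\le CD^{n+1}(1+m/D)^n$ for every $m\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.general}]
Fix $\lambda\ge\lambda_0$. If $\eps\le\min\{\frac1{4A},\frac1{R\lambda}\}$, the four claims show that (a), (b), (c) hold for all integers $m\in[\lambda,R\lambda]$, with $B=CD(D+\lambda)^n$. By Proposition \ref{prop.count}, the spectral projection of $\Box$ onto $[0,\lambda]$, on scalar forms of $(U,\omega_{\eps,0})$, has rank at most $CD(D+\lambda)^n$.

Let $k\le\cN_X(\lambda)$ be an integer. Test forms on $\Xr$ are dense in the form domain of the Friedrichs extension. So are test forms on $U$, because the analytic subset $\Xr\setminus U$ has zero capacity in $\Xr$. Since $\Delta=2\Box$, there is a $k$-dimensional space of test forms on $U$ on which $Q(u)\le\frac34\lambda\|u\|^2$ for the metric $\omega$. As $\eps\to0$, the metrics $\omega_{\eps,0}$ converge to $\omega$ smoothly on compact subsets of $U$. Hence, for small $\eps$, we have $Q(u)\le\lambda\|u\|^2$ on the same space for the metric $\omega_{\eps,0}$. The min-max principle gives $k\le CD(D+\lambda)^n$.
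\end{proof}

\section{Proof of Theorem \ref{thm.weyl} and Corollary \ref{cor.heat}}

Let $\omega$ be any K\"ahler form on $\PP^N$. For an open set $W\subset\Xr$, denote by $\cN_W^{p,q}$ and $\cN_W$ the counting functions of the Friedrichs extension on $W$. They increase with $W$. For $x\in\PP^N$, let $B(x,\rho)=\{|z|<\rho\}$, where $z$ are the affine coordinates given by a unitary basis of $\C^{N+1}$ whose first vector represents $x$. In this section $C'$ denotes constants that may depend on $X$ and $\omega$, but not on $x$, $\rho$ or $\lambda$.

We have to show that the singular set does not contribute to the leading term. The constant in Proposition \ref{prop.general} is the same for all metrics, and this allows us to magnify a small ball.

\begin{claim}\label{claim.ball}
There is $\rho_0>0$ such that, for $x\in X$, $\rho<\rho_0$ and $W=\Xr\cap B(x,\rho)$,
$$
\limsup_{\lambda\to\infty}\lambda^{-n}\cN_W(\lambda)\le C'\rho^{2n}.
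$$
\end{claim}

\begin{proof}
By compactness there are $a,\rho_0>0$, independent of $x$, such that $\omega=i\p\db\varphi$ on $B(x,3\rho_0)$ for a smooth function with $|\varphi|\le a|z|^2$. To get $\varphi$, subtract from a local potential its Taylor polynomial of order one. Put $\Gamma=(36a\rho^2)^{-1}$ and consider the strictly plurisubharmonic functions
$$
\varphi_1=1+\Gamma\varphi,\qquad\varphi_2=\log(1+|z|^2/\rho^2).
$$
On $B(x,3\rho)$ we have $\frac34\le\varphi_1\le\frac54$. Moreover, $\varphi_2\le\log2<\frac34$ for $|z|\le\rho$, and $\varphi_2\ge\log5>\frac54$ for $|z|\ge2\rho$. So a regularized maximum of $\varphi_1$ and $\varphi_2$ \cite[I.5.18]{Demailly} is smooth and strictly plurisubharmonic, equals $\varphi_1$ on $B(x,\rho)$, and extends by $\varphi_2$ outside $B(x,2\rho)$.

Up to a constant, $\varphi_2$ is the weight of the pullback of the Fubini--Study metric of $\cO(1)$ by a dilation. We have therefore constructed a smooth metric on $\cO_{\PP^N}(1)$ whose curvature $\omega'$ is a K\"ahler form equal to $\Gamma\omega$ on $B(x,\rho)$. By scaling, monotonicity and Proposition \ref{prop.general}, for large $\lambda$,
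$$
\cN_{(W,\omega)}(\lambda)=\cN_{(W,\omega')}(\lambda/\Gamma)\le\cN_{(X,\omega')}(\lambda/\Gamma)\le CD(D+36a\rho^2\lambda)^n .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.weyl}]
Write $w=\binom np\binom nq/((4\pi)^nn!)$. If $W_0$ is a relatively compact open subset of $\Xr$ with smooth boundary, the classical Weyl law for the Dirichlet problem says that $\lambda^{-n}\cN^{p,q}_{W_0}(\lambda)\to w\Vol(W_0)$. Exhausting $\Xr$ by such sets, we get $\liminf\lambda^{-n}\cN_X^{p,q}(\lambda)\ge w\Vol(\Xr)$.

The singular set $\Xs$ is algebraic of dimension at most $n-1$. So, for small $\rho$, it is covered by balls $B(x_j,\rho)$, $1\le j\le k$, with $x_j\in\Xs$ and $k\le C'\rho^{2-2n}$. Put $W_j=\Xr\cap B(x_j,\rho)$, and choose $W_0$ as above containing the part of $X$ outside these balls. Take functions $\chi_0,\dots,\chi_k$ on $X$ that are restrictions of smooth real functions on $\PP^N$, are subordinate to this cover, and satisfy $\sum\chi_j^2=1$. For a test form $u$ on $\Xr$,
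$$
\sum_j(\Delta\chi_ju,\chi_ju)=(\Delta u,u)+\sum_j\big\||d\chi_j|u\big\|^2\le(\Delta u,u)+M_\rho\|u\|^2,
$$
with $M_\rho$ independent of $u$. The map $u\mapsto(\chi_ju)_j$ is an isometry that preserves bidegrees. By the min-max principle, $\cN_X^{p,q}(\lambda)\le\sum_j\cN^{p,q}_{W_j}(\lambda+M_\rho+1)$. Claim \ref{claim.ball} now gives
$$
\limsup_{\lambda\to\infty}\lambda^{-n}\cN_X^{p,q}(\lambda)\le w\Vol(\Xr)+C'\rho^2 .
$$
We conclude by letting $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.heat}]
The trace of $e^{-\tau\Delta}$ in bidegree $(p,q)$ is $\int_0^\infty e^{-y}\cN^{p,q}_X(y/\tau)\,dy$. So (1) follows from Theorems \ref{thm.bound} and \ref{thm.weyl} and dominated convergence.

For (2), let $\cD$ be the closure of one of the operators in the statement, defined on test forms. It is symmetric, and its domain is the form domain of $\Delta$ on the forms in question. By Theorem \ref{thm.weyl}, this domain embeds compactly in $L^2$. Hence $\ker\cD$ has finite dimension. Passing to its orthogonal complement, we may assume that $\cD$ is injective. Then $\cD$ has closed range and a compact inverse on this range.

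Let $\Pi$ be the orthogonal projection onto the range and put $K=\cD^{-1}\Pi$. The operator $\Pi K$ is self-adjoint, and therefore so is the compact operator
$$
K'=K+K^*(1-\Pi)=\Pi K+(1-\Pi)K+K^*(1-\Pi).
$$
It agrees with $\cD^{-1}$ on the range of $\cD$. Its range is thus dense, so it is injective. Its inverse is a self-adjoint extension of $\cD$ with discrete spectrum.
\end{proof}

\section{Proof of Theorem \ref{thm.smooth}}

Here we apply the results of Section 3 directly to $Y=X$ and $L=\cO_X(1)$, with the Fubini--Study metrics. For every $m\ge1$, condition (a) holds as in Claim \ref{claim.a}, and (b) follows from Lemma \ref{lem.hardy} with $f=0$. By the Hodge theorem, $N_{p,q}(m;0)=\dim H^q(X,\Omega^p\otimes L^{-m})$.

Put $\mathcal P(\lambda)=\sum_j\mu_j\lambda^{n-j}$, and let $X_i$ be the intersection of $X$ with $i$ general hypersurfaces of degree $m$. The exact sequence $0\to\Omega^1\to J\otimes L^{-1}\to\cO_X\to0$ gives
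\begin{equation}\label{eq.chern}
c(\Omega^1)=\sum_{j=0}^nc_j(J)(1-H)^{n+1-j}.
\end{equation}

We begin with the upper bound. By \eqref{eq.chern} and \eqref{eq.euler} with $E=\emptyset$, the number $e(X_i)$ is a linear combination of the $\mu_j$. The coefficient of $\mu_j$ is a polynomial in $m$ of degree at most $n-j$ that depends only on $n$, $i$ and $j$. Since $\mu_j\ge0$, we get $|e(X_i)|\le C\mathcal P(m)$. Lemma \ref{lem.lefschetz} and Poincar\'e duality give $b(X_i)\le|e(X_i)|+4b(X_{i+1})$ for $i<n$, and hence $b(X_i)\le C\mathcal P(m)$ for all $i$. By Lemma \ref{lem.betti}, condition (c) holds for $1\le m\le R\lambda$ with $B=C\mathcal P(\lambda)$. Proposition \ref{prop.count} yields $\cN_X(\lambda)\le C\mathcal P(\lambda)$ for all $\lambda\ge1$.

For the lower bound, let $m\ge3$. The same two formulas give
\begin{equation}\label{eq.lower}
(-1)^n\big(e(X)-e(X_1)\big)=\int_X\frac{c(\Omega^1)}{1-mH}=\sum_{j=0}^n\mu_j\frac{(m-1)^{n-j+1}+(-1)^{n-j}}m\ge c\,\mathcal P(m).
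\end{equation}
Write $\chi_i(p,j)=\chi(X_i,\Omega_{X_i}^p\otimes L^{-jm})$. Twisting the sequences \eqref{eq.sequences} by $L^{-jm}$, we find
$$
\chi_1(p,j)=\chi_0(p,j)-\chi_0(p,j+1)-\chi_1(p-1,j+1),
$$
where $\chi_1(-1,j)=0$. As $e(X_i)=\sum_p(-1)^p\chi_i(p,0)$, the left side of \eqref{eq.lower} is a linear combination of the numbers $\chi_0(p,j)$, $0\le p,j\le n$, with coefficients depending only on $n$. By Claim \ref{claim.twist} for $j\ge1$, and trivially for $j=0$,
$$
|\chi_0(p,j)|\le N_p(jm;0)\le32\,\cN_X\big(128\,n(n+1)m\big).
$$
Therefore $\cN_X(128\,n(n+1)m)\ge c\,\mathcal P(m)$ for every integer $m\ge3$. Given $\lambda\ge384\,n(n+1)$, we take $m=\lfloor\lambda/(128\,n(n+1))\rfloor$ and obtain $\cN_X(\lambda)\ge c\,\mathcal P(\lambda)$. \qed

\begin{thebibliography}{99}

\bibitem{AS} A. Adolphson and S. Sperber, \emph{On the degree of the $L$-function associated with an exponential sum}, Compositio Math. \textbf{68} (1988), 125--159.

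\bibitem{BMV} M. Batista, H. Mirandola, and F. Vit\'orio, \emph{Hardy and Rellich inequalities for submanifolds in Hadamard spaces}, J. Differential Equations \textbf{263} (2017), 5813--5829.

\bibitem{Bei} F. Bei, \emph{Degenerating Hermitian metrics and spectral geometry of the canonical bundle}, Adv. Math. \textbf{328} (2018), 760--800; arXiv:1607.00289.

\bibitem{BL} J. Br\"uning and M. Lesch, \emph{On the spectral geometry of algebraic curves}, J. Reine Angew. Math. \textbf{474} (1996), 25--66.

\bibitem{CMV} M. P. Cavalcante, A. Mendes, and F. Vit\'orio, \emph{Vanishing theorems for the cohomology groups of free boundary submanifolds}, Ann. Global Anal. Geom. \textbf{56} (2019), 137--146.

\bibitem{CLY} S.-Y. Cheng, P. Li, and S.-T. Yau, \emph{Heat equations on minimal submanifolds and their applications}, Amer. J. Math. \textbf{106} (1984), 1033--1065.

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

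\bibitem{Demailly} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, Grenoble, 2012.

\bibitem{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, Berlin, 1988.

\bibitem{GL} D. Grieser and M. Lesch, \emph{On the $L^2$-Stokes theorem and Hodge theory for singular algebraic varieties}, Math. Nachr. \textbf{246/247} (2002), 68--82; arXiv:math/9902062.

\bibitem{Gromov} M. Gromov, \emph{Spectral geometry of semi-algebraic sets}, Ann. Inst. Fourier \textbf{42} (1992), 249--274.

\bibitem{Hormander} L. H\"ormander, \emph{Generators for some rings of analytic functions}, Bull. Amer. Math. Soc. \textbf{73} (1967), 943--949.

\bibitem{HLWY} C. Huang, K. Liu, X. Wan, and X. Yang, \emph{Logarithmic vanishing theorems on compact K\"ahler manifolds I}, arXiv:1611.07671.

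\bibitem{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{LiTian} P. Li and G. Tian, \emph{On the heat kernel of the Bergmann metric on algebraic varieties}, J. Amer. Math. Soc. \textbf{8} (1995), 857--877.

\bibitem{Nagase} M. Nagase, \emph{On the heat operators of normal singular algebraic surfaces}, J. Differential Geom. \textbf{28} (1988), 37--57.

\bibitem{Ohsawa} T. Ohsawa, \emph{Hodge spectral sequence on compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 265--274.

\bibitem{PS1} W. Pardon and M. Stern, \emph{$L^2$-$\bar\partial$-cohomology of complex projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 603--621.

\bibitem{PS2} W. Pardon and M. Stern, \emph{Pure Hodge structure on the $L_2$-cohomology of varieties with isolated singularities}, J. Reine Angew. Math. \textbf{533} (2001), 55--80; arXiv:alg-geom/9711003.

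\bibitem{Pati} V. Pati, \emph{The heat trace on singular algebraic threefolds}, J. Differential Geom. \textbf{37} (1993), 245--261.

\bibitem{VW} C. Vafa and E. Witten, \emph{Eigenvalue inequalities for fermions in gauge theories}, Comm. Math. Phys. \textbf{95} (1984), 257--276.

\bibitem{Zelditch} S. Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998), 317--331.

\bibitem{Zucker} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

\end{thebibliography}

\end{document}
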